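\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rep}{Rep}
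\DeclareMathOperator{\KZ}{KZ}

\title{The supergroup of a generic $R$--matrix\\
and a braided version of Deligne's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\cC$ be a finitely generated complex braided tensor category of moderate
growth whose squared braidings have their eigenvalues in a torsion--free
group. We prove that $\cC$ is the representation category of an algebraic
supergroup, with the associator and braiding given by the
Knizhnik--Zamolodchikov equations. In particular, this holds for the comodules
of every quantum (super)group defined by an $R$--matrix that is generic in
this sense. Neither semisimplicity nor unitarity nor a deformation parameter
is assumed.
\end{abstract}

\section{Introduction}
A quantum group or supergroup can be obtained by quantizing a Lie
(super)algebra, or by applying the RTT construction \cite{RTF} to a solution
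of the Yang--Baxter equation. Scheunert \cite{Sch} constructs
$\mathrm{SPO}_q(2n|2m)$ in the second way, and stresses that the expected
agreement of the two methods is far from established. The second method makes
no reference to Lie theory. In its strongest form, the question is therefore
whether an \emph{arbitrary} $R$--matrix has a supergroup behind it. For
involutive $R$--matrices this is answered by Deligne's theorem \cite{Del}: a
symmetric tensor category of moderate growth over an algebraically closed
field of characteristic zero is the category $\Rep(G,z)$ of representations of
an affine supergroup $G$ on which a given element $z$ acts by the parity. For
braided categories there are further examples at roots of unity. We shall show
that roots of unity are the only obstruction.

Call an additive subgroup $\Lambda\subset\CC$ \emph{non--resonant} if
$\Lambda\cap\ZZ=0$. Let $G$ be an algebraic supergroup with Lie superalgebra
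$\g$, and let $t\in\g\ot\g$ be even, supersymmetric and $G$--invariant. We say
that $t$ is non--resonant if its eigenvalues on all tensor products $X\ot Y$
lie in such a $\Lambda$. The \emph{Drinfeld category} $\KZ(G,z,t)$ is then
$\Rep(G,z)$ with its usual tensor product, the braiding
$\mathrm{flip}\circ e^{\pi it}$, and the Knizhnik--Zamolodchikov (KZ)
associator $\Phi_{\rm KZ}(t_{12},t_{23})$. Our main result, Theorem~5, says the
following.

\medskip\noindent
\emph{Let $\cC$ be a complex braided tensor category of moderate growth,
generated by an object $V_0$. Then $\cC$ is braided equivalent to a Drinfeld
category with non--resonant $t$ if and only if the eigenvalues of the squared
braidings on the objects $V_0^{\ot a}\ot V_0^{\ot b}$ generate a torsion--free
subgroup of $\CC^\times$.}
\medskip

The closest earlier results assume that the braiding is infinitesimally close
to a symmetry. Drinfeld \cite{Dri} treats formal deformations, and Etingof and
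Gelaki \cite{EG} treat categories in which the squared braiding of any two
simple objects is the identity. For numerical parameters there are
classifications with prescribed fusion rules \cite{KW}, \cite{TW}, and for
$R$--matrices of Hecke type \cite{Hai}. The theorems of Drinfeld--Kohno type
\cite{Koh}, \cite{Dri}, \cite{KL}, \cite{Gee} start from a given Lie
(super)algebra. Here the supergroup has to be found.

The paper has two parts. Sections 2 to 4 apply to all braided tensor
categories of moderate growth, and the hypothesis on the eigenvalues is used in
Sections 5 to 7. Section 2 draws consequences from a linear relation among
braids. In Section 3 we degenerate a category to an analogue of a Levi
subgroup, and in Section 4 we iterate this until an essentially finite
category remains. Section 5 deals with the finite case and reduces the problem
to triangular $R$--matrices. In Section 6 we show that these give monodromy
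representations of KZ systems. The supergroup is constructed in Section 7, and
Section 8 discusses the result.

Our terminology is that of Ref.~\cite{EGNO}. Thus tensor categories are
abelian and rigid, with objects of finite length, and $\End(\one)$ is the base
field. All fields contain $\CC$. We write $X^n$ for $X^{\ot n}$, and
$X\preceq Y$ if $X$ is a subquotient of a sum of copies of $Y$. The tensor
subcategory generated by $X$ is $\la X\ra$. Moderate growth means that
$g(X)=\sup_n\mathrm{length}(X^n)^{1/n}$ is finite for all $X$; over an
algebraically closed field we then have $\dim\End(X^n)\le g(X)^{2n}$. The
braiding is $c$, and $m_{X,Y}=c_{Y,X}c_{X,Y}$ is called the \emph{monodromy}.
The braid and pure braid groups are $B_n$ and $P_n$.

\section{Some consequences of moderate growth}
The use of $n!$ braids to produce duals is due to Etingof and Penneys
\cite{EP} and has been extended by McRae \cite{McR}. We need several variants.
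In this section $\cK$ is a linear abelian monoidal category with right exact
tensor product and $\one\ne0$. An object is \emph{flat} if tensoring with it
on either side is exact, and \emph{rigid} if it has a left and a right dual.
Rigid objects are flat.

In $B_n$, put $\kappa_j=\sigma_{n-1}\cdots\sigma_j$ and $\kappa_n=1$. Define
sets of $n!$ braids by $\Sigma_1=\{1\}$ and
$\Sigma_n=\{b\kappa_j\mid b\in\Sigma_{n-1},\,1\le j\le n\}$. Let $X$ carry a
Yang--Baxter operator, and let $J_n\subset X^n$ be $B_n$--stable subobjects
with $J_1\neq0$. Suppose that $\Sigma_n$ is linearly dependent on $J_n$, with
$n$ minimal. Write a relation as $\sum_j(h_j\ot1)\kappa_j=0$, and multiply it
on the right by $\kappa_j^{-1}$, where $j$ is the largest index with
$h_j\ne0$. Since $\kappa_i\sigma_l=\sigma_{l-1}\kappa_i$ for $l>i$, we obtain
\begin{equation}\label{rel}
h\ot1=\sum_i(a_i\ot1)\,\sigma_{n-1}\,(b_i\ot1)\quad\text{on }J_n ,
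\qquad h|_{J_{n-1}}\neq0 ,
\end{equation}
where $h,a_i,b_i$ are linear combinations of elements of $B_{n-1}$.

\begin{lemma}\label{count}
Let $X$ be flat, with a Yang--Baxter operator $c$. Let
$0=R_0\subset R_1\subset\dots\subset R_l\subset X$, and let
$\epsilon_i:R_i\to\one$ be epimorphisms vanishing on $R_{i-1}$. Suppose that
$c(R_i\ot X)\subset X\ot R_i$, and that $(1\ot\epsilon_i)c=\epsilon_i\ot1$ on
$R_i\ot X$. Then $\Sigma_l$ is linearly independent on $R_1\ot\dots\ot R_l$.
\end{lemma}
\begin{proof}
Consider a relation $\sum_{i\le j}(h_i\ot1)\kappa_i=0$. Its $i$th term takes
values in $X^{l-1}\ot R_i$, so $1\ot\epsilon_j$ kills all terms but the last.
Hence $h_j$ vanishes on $\bigotimes_{i\ne j}R_i$, and its coefficients are
zero by induction.
\end{proof}

\begin{lemma}\label{ore}
Let $X\ne0$ be an object of a braided tensor category with
$\dim\End(X^n)<n!$ for some $n$. For each $U\in\la X\ra$ there is a $Q\ne0$
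such that $Q$ and $Q\ot U$ are subquotients of sums of tensor powers of $X$.
\end{lemma}
\begin{proof}
It suffices to treat $U=X^*$. Take $J_n=X^n$ in \eqref{rel}. Attach
$\one\to X\ot X^*$ to the last input and $X\ot{}^*X\to\one$ to the last
output, letting the two new legs cross by $c^{-1}$. This turns the identity of
$X$ into the Drinfeld isomorphism ${}^*X\to X^*$. By naturality, it turns
$c_{X,X}$ into the composite $X\ot{}^*X\to\one\to X\ot X^*$. Thus $Q=\im h$
satisfies $Q\ot X^*\preceq X^{n-2}$.
\end{proof}

The next lemma is essentially a special case of the main theorem of
Ref.~\cite{McR}.

\begin{lemma}\label{change}
Let $\cC$ be a complex braided tensor category of moderate growth. Any other
braided monoidal structure with the same bifunctor $\ot$ and the same unit is
rigid.
\end{lemma}
\begin{proof}
The internal Hom $[X,Y]\cong Y\ot X^*$ depends only on the bifunctor. We must
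show that the canonical map $\phi:X\ot X^*\to[X,X]$ of the new structure is
invertible. Use \eqref{rel} for the new structure, and pair the first $n-1$
outputs with $(X^{n-1})^*$. This shows that the composite of an epimorphism
$U\to\one$ with the unit $\one\to[X,X]$ factors through $\phi$. The image of
$\phi$ is a left ideal of $[X,X]$, so $\phi$ is onto. Its source and target
have the same length.
\end{proof}

From now on we assume that $\one$ is simple, that the base field is
$\End(\one)$, and that $\cK$ has a generating class of rigid objects, called
\emph{free}, which is closed under $\oplus$ and $\ot$. A morphism $f:Y\to X$
is \emph{left regular} if there are a free $U$, an epimorphism $u:U\to\one$,
and $g:U\ot X\to Y$ with
\begin{equation}\label{reg}
f\circ g\circ(1_U\ot f)=u\ot f .
\end{equation}
Right regularity is the mirror condition, and \emph{regular} means both.

\begin{lemma}\label{regular}
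(a) An epimorphism onto a rigid object is regular, and so is its composite
with a regular monomorphism. A monomorphism between rigid objects is regular
if and only if its two transposes are epimorphisms.

(b) The kernel, image and cokernel of a left regular morphism $f$ between rigid
objects have left duals. If $f$ is regular, they are rigid, the inclusions of
the kernel and the image are regular, and $(\im f)^*=\im(f^*)$.
\end{lemma}
\begin{proof}
(a) For an epimorphism $Y\to X$, condition \eqref{reg} says that
$\mathrm{coev}\circ u$ lifts along $Y\ot X^*\to X\ot X^*$. For a monomorphism
$Y\to X$, it says the same for $Y\ot X^*\to Y\ot Y^*$. Such lifts exist along
any epimorphism, because the free objects generate and $\one$ is simple.
Conversely, a lift in the second case shows that the epimorphism
$1\ot u:Y^*\ot U\to Y^*$ factors through $X^*$. For the composite, compose the
two maps $g$.

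(b) Bending the legs in \eqref{reg} gives $g'$ with
$f^*g'(f^*\ot1)=f^*\ot u$. Put $q=1\ot u-g'(f^*\ot1):X^*\ot U\to X^*$. Then
$f^*q=0$, and $1_N\ot q$ acts as $1\ot u$ on $\ker(1_N\ot f^*)\ot U$. Hence
$\im(1_N\ot q)=\ker(1_N\ot f^*)$ for every $N$. Since $q(q\ot1)=q\ot u$, we can
repeat this with $q$ in place of $f^*$ and obtain $q'$. Therefore
$\ker(1_N\ot f^*)=\coker(1_N\ot q')=N\ot\ker f^*$, and
\[
\Hom(N'\ot\coker f,N)=\Hom(N',N\ot\ker f^*).
\]
So $\ker f^*$ is a left dual of $\coker f$. The image and the kernel of $f$
are the cokernels of the left regular morphisms formed from $f$ as $q$ and $q'$
were formed from $f^*$. The maps $fg$ and $u\ot1-g(1\ot f)$ show that their
inclusions are left regular. The rest follows from the mirror argument and (a).
\end{proof}

\begin{lemma}\label{split}
Let $P$ be rigid, with a Yang--Baxter operator $c$ and with $\dim\End(P^n)<n!$
for some $n$. Let $R\subset P$ satisfy $c(R\ot P)=P\ot R$. Suppose that either
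$c(P\ot R)=R\ot P$, or the image of $R^n$ in $P^n$ is $B_n$--stable for all
$n$. Then $R\to P$ is regular, and $R$ and $P/R$ are rigid.
\end{lemma}
\begin{proof}
Assume $R\ne0$, and let $J_n$ be the sum of the translates under $B_n$ of the
image of $R^n$. In both cases $J_n$ lies in $P^{n-1}\ot R$ and in
$R\ot P^{n-1}$. In \eqref{rel}, choose a free $Y$ and $y:Y\to J_{n-1}$ with
$hy\ne0$. The right hand side defines a map $Y\ot P\to P^{n-1}\ot R$ whose
restriction to $Y\ot R$ is $hy\ot1$. Bend $P^{n-1}$ to the left and compose with
a suitable map from a free object. This gives an epimorphism $u:U\to\one$ and a
map $g:U\ot P\to R$ restricting to $u\ot1_R$. Thus $R\to P$ is left regular. So
is $g$, regarded as a map to $P$, and its image is $R$. Now apply
Lemma~\ref{regular} and the mirror argument.
\end{proof}

\section{Degeneration along a valuation}
Let $\cD$ be a braided tensor category of moderate growth over an
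algebraically closed field $k$. A \emph{valuation} is a real function $\nu$ on
the non--zero objects which is monotone for $\preceq$ and satisfies
\[
\nu(X\oplus Y)=\max(\nu(X),\nu(Y)),\qquad \nu(X\ot Y)=\nu(X)+\nu(Y).
\]
For a reductive group, the largest weight of a fixed cocharacter is an example.
We are going to construct analogues of the corresponding Levi subgroup and
weight filtration. The classical model is the degeneration of a group to the
boundary of a semigroup \cite{Vin}.

Put $\cZ=\cD\boxtimes\cD^{\rm rev}$, $X_+=X\boxtimes\one$ and
$X_-=\one\boxtimes X$. The functor $\mu:\cZ\to\cD$,
$X\boxtimes Y\mapsto X\ot Y$, is central. Its right adjoint sends $\one$ to
the canonical commutative algebra $A\in\mathrm{Ind}\,\cZ$. Modules over a
commutative algebra form a monoidal category, in which the free module on $Y$
has a half--braiding $c_{N,Y}$ that is natural in the module $N$. We have
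\begin{equation}\label{adj}
\Hom_A(Y\ot A,Y'\ot A)=\Hom_\cD(\mu Y,\mu Y'),
\end{equation}
compatibly with composition and tensor products. The identity of $X$ thus gives
a natural monoidal isomorphism $T_X:X_+\ot A\to X_-\ot A$. It plays the role
of the matrix $T$ of the RTT relations.

The \emph{coefficient object} of a map $Y\to Y'\ot A$ is the least
$A'\subset A$ such that the map takes values in $Y'\ot A'$. Let $\cf(X)$ be that
of $T_X$; that of $T_X^{-1}$ is $\cf(X^*)$. If $\cD$ is written as the category
of comodules over a coalgebra, then $A$ is this coalgebra regarded as a
bicomodule. Hence the $\cf(X)$ are exactly the subobjects of $A$ of finite
length. Their inclusions, sums and products correspond to $\preceq$, $\oplus$
and $\ot$.

Give $\cf(X)$ the degree $\nu(X)$. This defines a filtration $A_{\le r}$
($r\in\RR$), with Rees algebra $\tilde A=\bigoplus_rA_{\le r}$ and associated
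graded algebra $\bar A$. In $\bar A$, a product of non--zero homogeneous
subobjects is non--zero. Call a graded module \emph{negligible} if each
homogeneous subobject of finite length is annihilated by some
$\cf(X)\subset\tilde A_{\nu(X)}$. Negligible modules form a localizing
subcategory. Free resolutions show that all Tor's with a negligible module are
negligible. We therefore get monoidal quotient categories $\cO$ and $\cK$ of the
graded $\tilde A$-- and $\bar A$--modules, and a reduction functor
$\cO\to\cK$, written $f\mapsto\bar f$.

The free objects are the finite sums of shifted modules $Y\ot\tilde A$ or
$Y\ot\bar A$ with $Y\in\cZ$. We denote them by $Y$ and omit shifts from the
notation. They have no non--zero negligible submodules. The unit of $\cK$ is
simple, so Section 2 applies to $\cK$ over the field $k'=\End(\one)$. By
Lemma~\ref{count}, if a filtration of $X_\pm$ in $\cK$ has $l$ layers
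isomorphic to $\one$, then $l!\le g(X)^{2l}$, whence
\begin{equation}\label{bound}
l\le 3\,g(X)^2 .
\end{equation}
This has two consequences for a rigid object $N$ such that $N$ and $N^*$ are
both subquotients of one $X_+$, or of one $X_-$. First,
$\dim_{k'}\End(N^n)$ grows at most exponentially. Second, chains of subobjects
$R\subset N$ with $N/R$ rigid have bounded length. Indeed, by
Lemma~\ref{regular} each layer $M\neq0$ is rigid and $M^*$ is a subquotient of
$N^*$, so $M\ot N^*$ has a subquotient $\one$.

Let $\bar T_X:X_+\to X_-$ be the leading term of $T_X$, and define
$\tp(X)=X_+/\ker\bar T_X\ne0$. The image of $\bar T_X^{\ot n}$ is
$B_n$--stable, because $T$ is natural and monoidal. By Lemmas~\ref{split} and
\ref{regular}, $\bar T_X$ is regular. So is the leading term of
$T_{X^*}^{-1}=T_X^*$, whose image is $\tp(X)^*$. Let $\cL\subset\cK$ consist of
the subquotients of finite sums of tensor products of objects $\tp(X)$ and
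$\tp(X)^*$.

\begin{lemma}\label{levi}
The category $\cL$ is a braided tensor category over $k'$. For $M\in\cL$, the
map $c_{M,X_+}$ carries $M\ot R$ onto $R\ot M$ for every $R\subset X_+$, and it
induces the braiding of $\cL$ on subquotients.
\end{lemma}
\begin{proof}
Call a subquotient $R_1/R_0$ of $Y$ \emph{pure} if $R_0$, $R_1/R_0$ and $Y/R_1$
are flat. Let $P$ be a sum of tensor products of the generators of $\cL$. It is
rigid. It is a pure subquotient of some $X_+$, and also of a sum of shifted
objects $Y_-$.

Since $c_{Y_-,X_+}=c_{X_+,Y_-}^{-1}$, this map respects all subobjects of both
factors. Hence, if $M$ is a pure subquotient of $Y_-$, then $c_{M,X_+}$ respects
all subobjects of $X_+$. It induces $\beta_{M,N}:M\ot N\to N\ot M$ for every
subquotient $N$ of $X_+$. This map is natural in $M$. It is natural in $N$
because it respects graphs of morphisms, and it inherits the hexagon
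identities. If $N$ is pure, it also respects all subobjects of $M$.

Thus Lemma~\ref{split} applies to $\beta_{P,P}$ and any $R\subset P$. A
subquotient $R_1/R_0$ of $P$ is the kernel of $P/R_0\to P/R_1$, so it is rigid
and pure, with duals in $\cL$. Lengths and Hom spaces are finite by
\eqref{bound}.
\end{proof}

We now compare the filtrations of $X_+\ot A$ and $X_-\ot A$. For $j\in\RR$, let
\[
L_j=\bigoplus_r\,(X_-\ot A_{\le r})\cap T_X(X_+\ot A_{\le r+j})
\ \subset\ X_-\ot\tilde A ,
\]
and let $F'_j\subset X_-$ be its image in $\cK$. Define $F_j\subset X_+$ in the
same way from $T_X^{-1}$. The Zassenhaus lemma gives, up to a shift,
\begin{equation}\label{zass}
\gr_jX:=F_j/F_{<j}\ \cong\ F'_{-j}/F'_{<-j}\,.
\end{equation}
The highest non--zero piece is $\gr_{\nu(X)}X=\tp(X)$. Likewise, the lowest
has degree $-\nu(X^*)$.

\begin{lemma}\label{filt}
The filtrations $F$ and $F'$ have finitely many steps. Their layers are the
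objects \eqref{zass}, and all $\gr_jX$ belong to $\cL$.
\end{lemma}
\begin{proof}
We first show that a map $x:Y\to X_+\ot A_{\le r}$, with $Y\in\cZ$ and with $Tx$
of degree $\le r+j$, generates a subobject of $\gr_jX$ that lies in $\cL$. We
may assume that $Y=Y_1\boxtimes Y_2$. By \eqref{adj}, there is a
$\phi:Y_1\ot Y_2\to X$ with
\[
x=\phi_+(1\ot T_{Y_2}^{-1}),\qquad Tx=\phi_-(T_{Y_1}\ot1).
\]
Passing to quotients, we may assume that the adjoint maps $Y_1\to X\ot Y_2^*$ and
$Y_2\to{}^*Y_1\ot X$ are monomorphisms. Then $x$ has degree $\nu(Y_2^*)$ and
$Tx$ has degree $\nu(Y_1)$. The induced map to $\gr_jX$ is zero unless these
numbers are $r$ and $r+j$. In that case the two sides of \eqref{zass} show that
it kills the kernel of the leading term of $T_{Y_2}^{-1}$, and also that of
$T_{Y_1}$. So it factors through $\tp(Y_1)\ot\tp({}^*Y_2)^*$, as required.

Next we perform Gaussian elimination. A \emph{matrix} is an $\tilde A$--module
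map between free objects. For $\delta\ge0$, let $s^\delta$ be the unit of $A$
placed in degree $\delta$. A non--zero matrix is $s^\delta$ times a matrix with
non--zero reduction, for a unique $\delta$, called its order. We have
$L_{j+\tau}=\{y\mid s^\tau y\in L_j\}$ for $\tau\geq0$.

Suppose that a matrix $f:Y\to X_-$ takes values in $L_j$ and generates $L_j$ in
$\cO$, and that $X_-/F'_j$ is rigid. This holds for $j<-\nu(X)$, with $f$ a
multiple of $T_X$ and $F'_j=0$. By Lemma~\ref{regular}, $\bar f$ is regular.
After replacing $U$ by a free object mapping onto it, we can lift $u$ and $g$ in
\eqref{reg} to matrices. Put
\[
p=u\ot1-fg,\qquad e_0=f,\qquad e_n=p\,(1_U\ot e_{n-1}),\qquad
\delta_n=\ord e_n .
\]
Then $\delta_1>0$, and
\begin{equation}\label{newton}
e_{n+1}=e_n(1_U\ot u\ot1)-e_1\bigl(1_U\ot g(1_U\ot e_{n-1})\bigr).
\end{equation}
Let $p_n:U^n\ot X_-\to X_-$ be the $n$th iterate of $p$. It is congruent to
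$u^{\ot n}\ot1$ modulo $L_j$, and $u$ is an epimorphism in $\cO$. Moreover,
$s^\tau p_n(U^n\ot L_{j+\tau})\subset\im e_n$. Consequently, in $\cO$,
\begin{equation}\label{lattice}
L_{j+\tau}=L_j+\im(s^{-\tau}e_n)\qquad(0\le\tau\le\delta_n).
\end{equation}

If $\delta_n\ge\delta_1+\delta_{n-1}$ for all $n\geq 1$, then \eqref{lattice}
shows that $F'$ is constant from $j$ on, so that $F'_j=X_-$. Otherwise
\eqref{newton} gives $\delta_{n+1}=\delta_n=:\tau<\infty$ for some $n\geq1$.
Put $e=s^{-\tau}e_n$. Then $\bar p(1\ot\bar e)\ne0$, whereas $\bar p$ kills
$U\ot F'_j$. By \eqref{lattice}, $F'_{<j+\tau}=F'_j$, the matrix $(f,e)$
generates $L_{j+\tau}$, and $M=F'_{j+\tau}/F'_j$ is non--zero. By the first
paragraph, $\gr_{-j-\tau}X$ lies in $\cL$, and $M$ is a shift of it.

The cokernel of either transpose of $M\to X_-/F'_j$ is a shifted object of
$\cL$. Its dual is a subobject of $M$ that maps to zero, so the cokernel
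vanishes. By Lemma~\ref{regular}, $X_-/F'_{j+\tau}$ is rigid, and the step can
be repeated. The process stops by \eqref{bound}. The argument for $F$ is the
same.
\end{proof}

Since $T$ is monoidal, $F_j(X\ot Y)$ contains
$\sum_{a+b\le j}F_a(X)\ot F_b(Y)$, and $F'_{<-j}(X\ot Y)$ contains
$\sum_{a+b>j}F'_{-a}(X)\ot F'_{-b}(Y)$. By \eqref{zass}, the lengths of the two
larger objects add up to the length of $X_+\ot Y_+$. So do the lengths of the
two smaller ones. Both inclusions are therefore equalities. Together with
Lemma~\ref{levi} and the naturality of the half--braiding, this gives our first
theorem.

\begin{theorem}\label{one}
The functor $\gr=\bigoplus_j\gr_j$ is a $k$--linear monoidal functor from $\cD$ to
the $\RR$--graded objects of $\cL$, with the following properties.

(a) The kernel of $\End(X)\to\End(\gr X)$ is nilpotent. If $X\preceq Y$, every
composition factor of $\gr X$ occurs in $\gr Y$.

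(b) The extreme degrees of $\gr X$ are $\nu(X)$ and $-\nu(X^*)$, and the highest
pieces $\tp(X)$ generate $\cL$.

(c) The map $\gr(c_{X,Y})$ sends $\gr_iX\ot\gr Y$ into
$\bigoplus_{j\le i}\gr Y\ot\gr_jX$, and its component with $j=i$ is the braiding
of $\cL$.
\end{theorem}

\section{Reduction to finite categories}
Suppose now that $\cD$ is generated by non--zero objects $W_1,\dots,W_r$. Put
$E=\bigoplus_iW_i\ot W_i^*$ and $\cD_0=\la E\ra$. Call $X\ne0$
\emph{homogeneous} if $X\ot X^*\in\cD_0$, and say that $X$ and $Y$ have the same
degree if $X\ot Y^*\in\cD_0$. A non--zero subquotient of $X$ has the degree of
$X$. Hence objects of different degrees have no common composition factor, and
$\cD$ is graded by an abelian group, with trivial component $\cD_0$.

\begin{lemma}\label{val}
If $\cD_0$ is not a finite tensor category, then $\cD$ has a valuation with
$\nu(W_i\ot W_i^*)=1$ for some $i$.
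\end{lemma}
\begin{proof}
We follow Berkovich's proof that spectra are non--empty \cite{Ber}. Consider the
monotone subadditive functions $\nu$ on $\cD_0$ that take sums to maxima and
satisfy $\nu(\one)=0$ and $\nu(E\ot X)=\nu(X)+1$. Put
$|X|=\min\{n\mid X\preceq E^n\}$. As $\cD_0$ is not finite, $|E^n|=n$. Therefore
$\lim_n(|X\ot E^n|-n)$ is such a function. The bound $\nu(X)\ge-\nu(X^*)$ and
Zorn's lemma give a minimal one, $\nu$.

The function $\lim_n\nu(X^n)/n$ belongs to our set and is $\le\nu$, so
$\nu(X^n)=n\nu(X)$. For fixed $Y$, the same then applies to the decreasing limit
$\lim_n(\nu(X\ot Y^n)-n\nu(Y))$. Thus $\nu$ is additive.

Tensoring with a dual shows that the group completion of the monoid of non--zero
objects of $\cD_0$ embeds into that of all homogeneous objects. Since $\RR$ is
divisible, $\nu$ extends additively. Tensoring with a dual also shows that the
other axioms hold in each degree. For an arbitrary object, take the maximum over
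its homogeneous components.
\end{proof}

Let $\cC=\la V_0\ra$ be a complex braided tensor category of moderate growth, and
put $V=V_0\oplus V_0^*$. Let $\Gamma$ be the group generated by the eigenvalues
of all $m_{V_0^a,V_0^b}$. A \emph{model} consists of a braided tensor category
$\cD$ over an algebraically closed field, a self--dual generator
$W=W_1\oplus\dots\oplus W_r$ with indecomposable $W_i$, and a Yang--Baxter
operator $\gamma$ on $W$, subject to the following conditions.

\begin{itemize}
\item[(M1)] The operator $\gamma$ sends $W_i\ot W$ into
$\bigoplus_{j\le i}W\ot W_j$, and its component with $j=i$ is the braiding of
$\cD$.
\item[(M2)] For every $n$, the action of $\CC B_n$ on $W^n$ factors through its
image in $\End(V^n)$, with nilpotent kernel.
\item[(M3)] There is a class $\cP\ni\one$ of objects of $\cD$, closed under
subquotients, extensions and tensor products, whose monodromies have
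eigenvalues in $\Gamma$. For each $U\in\cD$ there is a non--zero $Q\in\cP$ with
$U\ot Q\in\cP$.
\end{itemize}

By Lemma~\ref{ore}, $(\cC,V,c)$ is a model. In any model, order the summands
$W_{i_1}\ot\dots\ot W_{i_{2n}}$ of $W^{2n}$ lexicographically, and refine this to
a composition series. By (M1), Lemma~\ref{count} applies to the cabling of
$\gamma$. So by (M2), the multiplicity $l$ of $\one$ in $W^{2n}$ satisfies
$l!\le g(V)^{4nl}$. As $W$ is self--dual,
\begin{equation}\label{uniform}
\mathrm{length}(W^n)\le l\le3\,g(V)^{4n}.
\end{equation}
Thus $\cD$ has moderate growth, and $r$ is bounded independently of the model.

Suppose that $\cD_0$ is not finite. Apply Theorem~\ref{one} to the valuation of
Lemma~\ref{val}, and extend the scalars of $\cL$ to an algebraic closure of $k'$.
This extension is separable, so the result is again a tensor category. We claim
that $(\la\gr W\ra,\gr W,\gr\gamma)$ is a model.

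Condition (M1) follows from (c), if the $\gr_jW_i$ are ordered lexicographically
in $(i,j)$. Condition (M2) follows from (a). For (M3), let $\cP'$ be the Serre
class generated by the $\tp(Q)$ with $Q\in\cP$. We have
$\tp(X)\ot\tp(Y)=\tp(X\ot Y)$, and by (c) the monodromy on this object is induced
by $m_{X,Y}$. Hence $\cP'$ is closed under tensor products and has eigenvalues in
$\Gamma$. Since $\tp(U)\subset\tp(U\ot Q)\ot\tp(Q)^*$, the $\tp(Q)$ generate
$\cL$. Lemma~\ref{ore} now gives the last part of (M3) in $\cL$. We may take $Q$
simple there, and then it lies in $\la\gr W\ra$ by (a).

By (b), some $\gr W_i$ has at least two non--zero pieces, so $r$ has increased. A
model with maximal $r$ therefore proves the following theorem.

\begin{theorem}\label{two}
There is a model for which $\cD_0$ is a finite tensor category.
\end{theorem}

\section{Finite categories and triangular $R$--matrices}
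The finite case rests on the action of the modular group on projective
characters \cite{Lyu}, \cite{CW}, \cite{GR}.

\begin{lemma}\label{finite}
Let $\cF$ be a finite braided tensor category over an algebraically closed field
$k$, with unipotent monodromies. Then $m_{12}$ and $m_{23}$ commute on every
$X_1\ot X_2\ot X_3$. Equivalently, $P_3$ acts through an abelian group.
\end{lemma}
\begin{proof}
\emph{Step 1.} We may replace $\cF$ by the target of a surjective braided tensor
functor. By Deligne's theorem, the M\"uger center of $\cF$ has a super fiber
functor. Its right adjoint sends $\one$ to a simple commutative algebra $A$. The
category of $A$--modules in $\cF$ is braided, and it is rigid by
Lemma~\ref{split}. Passing to it divides the Frobenius--Perron dimension by that
of $A$ \cite[Lemma 6.2.4]{EGNO}, which is at least $2$ unless $A=\one$. So we may
assume that the M\"uger center is $\mathrm{Vec}$, or $\mathrm{sVec}$ with odd
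line $f$.

The socle of the projective cover of $\one$ lies in the M\"uger center
\cite[\S8.10]{EGNO}. If it is $f$, we replace $\cF$ by the modules over
$\one\oplus(f\boxtimes f)$ in $\cF\boxtimes\cF$. The M\"uger center is again
$\mathrm{sVec}$, and the socle becomes $\one$. Thus we may assume that $\cF$ is
unimodular.

The Drinfeld morphisms give a self--dual natural automorphism $\Theta$ with
$\Theta_{X\ot Y}=m_{X,Y}^2(\Theta_X\ot\Theta_Y)$. The unipotent square root
$\theta$ of its unipotent part is a ribbon twist. A unimodular ribbon category is
spherical, and hence its Drinfeld center $Z$ is modular
\cite[Lemma 5.9, Theorem 5.11]{ShR}.

Let $Z_0\subset Z$ be generated by $\cF$ and $\cF^{\rm rev}$. The twist $\theta$
of $Z$ is unipotent on $Z_0$. By \cite[\S4]{ShN}, the Frobenius--Perron index of
$Z_0$ in $Z$ is the dimension of the M\"uger center of $\cF$. So either $Z=Z_0$,
or $Z=Z_0\oplus Z_1$ is the grading by the monodromy with $f$.

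\emph{Step 2.} We show that one component $Z_\epsilon$ is semisimple, with
$\theta^2$ a scalar on it. Let $H\subset\mathrm{Gr}(Z)\ot k$ be spanned by the
classes of projective objects. Let $\mu_X$ be multiplication by $[X]$. Let
$\lambda_X$ multiply the class of a simple $Y$ by the scalar $\lambda_X(Y)$, the
partial trace of $m_{X,Y}$ over $X$. We use the following facts \cite{Lyu},
\cite{GR}.

There are invertible operators $\mathsf S$, $\mathsf T$ on $H$ such that
$\mathsf T$ is induced by $[Y]\mapsto\theta_Y^{\pm1}[Y]$ and $\mathsf{STS}$ is
proportional to $\mathsf T^{-1}\mathsf S\mathsf T^{-1}$. Conjugation by
$\mathsf S$ interchanges $\mu_X$ and $\lambda_X$, up to replacing $X$ by $X^*$.
Moreover, projective objects have a modified trace which is compatible with
partial traces, and its value $\tau_Y$ on the identity of a simple projective $Y$
is non--zero.

Let $d$ be the Frobenius--Perron dimension. Let $H_\mu$ and $H_\lambda$ be the
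subspaces of $H$ on which $\mu_X=d(X)$, respectively $\lambda_X=d(X)$, for all
$X\in Z_0$. They are interchanged by $\mathsf S$, and $\mathsf T$ preserves
$H_\lambda$. The regular element $\Omega$ of $Z_0$ lies in $H_\mu$ and is fixed by
$\mathsf T$. Hence the non--zero vector $w=\mathsf T^{-1}\mathsf S\Omega$, which is
proportional to $\mathsf{STS}\,\Omega$, lies in $H_\lambda\cap H_\mu$.

The ring $\mathrm{Gr}(Z_0)$ acts transitively on each $\mathrm{Gr}(Z_\epsilon)$. By
the Perron--Frobenius theorem, each component of $w$ is a multiple of a strictly
positive vector. So for some $\epsilon$ we have $\lambda_X(Y)=d(X)$ for all simple
$Y\in Z_\epsilon$ and all $X\in Z_0$. Taking $X$ projective, we see that $Y$ is a
retract of $X^*\ot X\ot Y$. Thus $Y$ is projective, and $Z_\epsilon$ is
semisimple. For simple $X\in Z_0$, the modified traces of $m_{X,Y}^{\pm1}$ give
\[
\sum_{Y'}[X\ot Y:Y']\,\theta_{Y'}^{\pm1}\tau_{Y'}=d(X)\,\theta_Y^{\pm1}\tau_Y .
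\]
Again by Perron--Frobenius, both $\theta_Y\tau_Y$ and $\theta_Y^{-1}\tau_Y$ are
proportional to $d(Y)$. Hence $\theta_Y^2$ is constant.

\emph{Step 3.} A scalar multiple $\eta$ of $\theta$ is a natural involution on
$Z_\epsilon$. For $X,X'\in Z_0$ and $Y\in Z_\epsilon$, the balancing axiom gives
\[
y:=\eta_{X\ot X'\ot Y}(1\ot\eta_{X'\ot Y})
=(c_{X',X}\ot1)\bigl(1\ot\eta_{X\ot Y}(1\ot\eta_Y)\bigr)(c_{X,X'}\ot1).
\]
So both $y$ and $m_{X,X'}^{-1}y$ are involutions, and conjugation by $y$ inverts
$m_{X,X'}$. By naturality, the same holds for conjugation by
$1\ot\eta_{X'\ot Y}$.

Grade $\End(X_1\ot X_2\ot X_3\ot Y)$, with $Y\neq0$, by the signs under conjugation
with $\eta_{X_2\ot X_3\ot Y}$ and $\eta_{X_3\ot Y}$. Put $N=\log m$. Then $N_{12}$
has type $(-,+)$ and $N_{23}$ has type $(+,-)$. The second sign of $N_{12,3}$ and
the first sign of $N_{1,23}$ are negative. The logarithm of the full twist is
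$N_{12}+N_{12,3}=N_{23}+N_{1,23}$. Hence the $(+,-)$ component of $N_{12,3}$ is
$N_{23}$. The $(-,-)$ component of $[N_{12},N_{12,3}]=0$ now reads
$[N_{12},N_{23}]=0$.
\end{proof}

Assume from now on that $\Gamma$ is torsion--free, and take a model as in
Theorem~\ref{two}. For homogeneous $X$, the object $X_+\ot X^*_-$ defines an object
$X^\natural$ of the center of $\cD_0$, which is a finite category. The eigenvalues
of $m_{X^\natural,Y^\natural}$ are the ratios of the eigenvalues of $m_{X,Y}$. In a
finite category all such eigenvalues are roots of unity \cite{Eti}. So they are
equal to $1$ if $X,Y\in\cP$.

Let $\mathcal S$ be the set of composition factors of the $Q^\natural$ with
$Q\in\cP$ homogeneous. The matrix of multiplication by $Q^\natural$ has strictly
positive left and right eigenvectors, so reachability in its graph is a symmetric
relation. Thus a simple $Y$ lies in $\mathcal S$ as soon as $Y\ot Q^\natural$ has a
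factor in $\mathcal S$. By (M3), all $X^\natural$ have their factors in
$\mathcal S$. They therefore generate a category with unipotent monodromies.

It follows that $m_{X,Y}=b(X,Y)e^{N}$ for homogeneous $X$ and $Y$, where $b(X,Y)$
is a scalar and $N$ is nilpotent. By Lemma~\ref{finite}, the group commutator of
$m_{12}$ and $m_{23}$ on three homogeneous objects is a scalar. It equals $1$,
because $m_{23}$ has only one eigenvalue. Hence $P_3$ acts through abelian groups
in $\cD$. In particular $b$ is bimultiplicative, and by (M3) its values lie in
$\Gamma$.

Squaring is injective on $\Gamma$ and $\CC^\times$ is divisible, so there is a
homomorphic square root $\Gamma\to\CC^\times$. Since $P_3$ acts through abelian
groups, $c\circ b^{-1/2}e^{-N/2}$ is a symmetric braiding on $\cD$, and $N$ is
additive in each argument. Deligne's theorem gives a super fiber functor $\omega$.
If $\mathfrak h$ is the Lie superalgebra of its automorphism group, then
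$N=N_0+N_1$ is a supersymmetric tensor, with
$N_i\in\mathfrak h_i\ot\mathfrak h_i$.

The equation $[N_{12},N_{23}]=0$ says that the legs of $N_1$ anticommute, so they
generate a nilpotent algebra. The even part $\mathfrak h_0$ acts trivially on the
finite category $\cD_0$, hence by scalars on homogeneous objects. As $N$ is
nilpotent, $N_0$ acts by zero.

Choose in each $\omega(W_i)$ a basis of even and odd vectors in which the legs of
$N_1$ are strictly triangular. By (M1), the resulting basis $(x_i)$ of $\omega(W)$
satisfies
\begin{equation}\label{tri}
\gamma(x_i\ot x_j)\in q_{ij}\,x_j\ot x_i+\mathrm{span}\{x_a\ot x_l\mid l<i\},
\qquad q_{ij}q_{ji}\in\Gamma ,
\end{equation}
where $q_{ij}\in\CC^\times$. Specialize the matrix entries of $\gamma^{\pm1}$ to
$\CC$. By (M2) the traces of braids are complex numbers, so they do not change. We
arrive at the following result.

\begin{theorem}\label{three}
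If $\Gamma$ is torsion--free, there is a Yang--Baxter operator of the form
\eqref{tri} on a finite--dimensional complex vector space $W$ such that every
subgroup of $B_n$ has the same set of irreducible constituents on $W^n$ as on
$V^n$.
\end{theorem}

\section{Representations of KZ type}
Fix a non--resonant $\Lambda$, and let $\ell:e^{2\pi i\Lambda}\to\Lambda$ be the
inverse of $a\mapsto e^{2\pi ia}$. A \emph{KZ system} is a flat connection
$d-\sum_{i<j}t_{ij}\,d\log(z_i-z_j)$ with constant matrices $t_{ij}$, such that
all $t_S=\sum_{i<j\in S}t_{ij}$ have their eigenvalues in $\Lambda$. Its monodromy
representation is said to be \emph{of KZ type}.

We use the geometric description of braid representations found, for example, in
Refs.~\cite{BK} and \cite{God}. Consider a finite--dimensional representation of
$P_n$ in which all Dehn twists have eigenvalues in $e^{2\pi i\Lambda}$. On the
slice $z_1-z_2=1$, modulo translations, it gives a local system on $M_{0,n+1}$.
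This has a unique logarithmic extension $\cE$ to $\overline M_{0,n+1}$ with
exponents in $\Lambda$, and the extension is an exact functor \cite{DeE}.

The logarithmic $1$--forms are spanned by the $d\log((z_i-z_j)/(z_1-z_2))$, and
$t_{\{1,\dots,n\}}$ has to be $\ell$ of the full twist. Hence the representation is
of KZ type if and only if $\cE$ is a trivial bundle. For the same reason, monodromy
is a fully faithful functor on KZ systems.

For $n=4$, each boundary curve $D_S$ of $\overline M_{0,5}$ gives a representation
of $P_3$. We braid the strands of $S$ if $|S|=3$, and we cable them together if
$|S|=2$. The bundle of this representation is $\cE|_{D_S}$. Indeed, trivialize the
normal bundle over the open part of $D_S$. The resulting connection on
$\cE|_{D_S}$ has exponents in $\Lambda$. It differs from the one required only by
central logarithmic terms, which do not affect the bundle.

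\begin{lemma}\label{kz}
(a) For $n=3$, the representations of KZ type are closed under subquotients and
extensions.

(b) Let $n=4$. If $\cE$ is trivial on $D_{12}$ and $D_{123}$, then it is trivial on
$D_{234}$. If it is trivial on all boundary curves, then it is trivial.
\end{lemma}
\begin{proof}
By the residue formula, the degree of $\cE$ on any curve lies in
$\Lambda\cap\ZZ=0$. On $\mathbb P^1$, a subbundle of degree zero of a trivial
bundle is trivial with trivial quotient, and extensions of trivial bundles are
trivial. This proves (a), and shows that $c_1(\cE)=0$ in (b).

By \cite[Appendix B]{EV}, the integer $2\,\mathrm{ch}_2(\cE)$ equals
$\sum_{S,S'}(D_S\cdot D_{S'})\,\mathrm{tr}(\mathrm{Res}_S\mathrm{Res}_{S'})$.
Expanding in joint eigenvalues, we can write it as $\sum a_ib_i$, where
$\xi=\sum a_i\ot b_i$ is a symmetric element of $\Lambda\ot_\ZZ\Lambda$. We may
assume that $\Lambda$ is finitely generated.

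For any homomorphism $\delta:\Lambda\to\ZZ$, the exponents $a+\delta(a)$ give
another logarithmic extension. Thus $\sum(a_i+\delta(a_i))(b_i+\delta(b_i))$ is an
integer too, and $2\sum a_i\delta(b_i)\in\Lambda\cap\ZZ=0$. As $\delta$ is
arbitrary, $\xi=0$. Hence $\mathrm{ch}_2(\cE)=0$ and
$\chi(\cE)=\mathrm{rank}\,\cE$.

Let $\pi:\overline M_{0,5}\to\mathbb P^1$ forget the third point. Then
$D_{12}\cup D_{123}$ is a fiber, $D_{234}$ lies in another fiber, and $D_{13}$ is a
section. If $\cE$ is trivial on one fiber, it is trivial on the nearby fibers, so
$\pi^*\pi_*\cE\to\cE$ is generically invertible. Its determinant shows that
$\deg\pi_*\cE\le0$. The value of $\chi(\cE)$ shows that $\deg\pi_*\cE$ is the
length of $R^1\pi_*\cE$. So the degree is zero, the determinant vanishes nowhere,
and $\cE=\pi^*\pi_*\cE$. Both assertions follow.
\end{proof}

Now let $W$ be as in \eqref{tri}. As observed by Ufer \cite{Ufe}, $W$ is a
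Yetter--Drinfeld module over a pointed Hopf algebra with an abelian group $\Pi$ of
group--likes. To see this, impose the RTT relations on a triangular matrix of
generators, make the diagonal entries commute, and invert them. The $i$th diagonal
entry acts by $x_j\mapsto q_{ij}x_j$.

Filter the Hopf algebra by its coradical filtration and $W$ by its socle filtration
as a comodule. The formula $\delta(hx)=h_1x_{-1}S(h_3)\ot h_2x_0$ shows that the
action, like the coaction, respects these filtrations. We pass to the associated
graded objects, which does not change the constituents of the braid
representations. Let $H=\bigoplus H(n)$ be the Hopf subalgebra generated by $\Pi$
and the matrix coefficients of the graded module $W$. It is coradically graded, and
each $H(n)$ is finitely generated over $\CC\Pi$.

The \emph{weight} of a vector is the pair $\lambda=(g,\chi)$ formed by its
$\Pi$--degree and its character of $\Pi$. In $H$ we use the quotient of the left
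and right degrees, and the conjugation action. We write weights additively and put
\[
q(\lambda)=\chi(g),\qquad b(\lambda,\mu)=q(\lambda+\mu)/q(\lambda)q(\mu).
\]
Both $W$ and $H$ are spanned by weight vectors. On the group $\Xi$ generated by
their weights, $b$ takes values in the group generated by the $q_{ij}q_{ji}$. By a
\emph{module} we now mean a Yetter--Drinfeld module, graded in degrees $\ge0$, whose
pieces are finite--dimensional and spanned by vectors with weights in $\Xi$.

For $\lambda=(g,\chi)$, the Verma module is
$M(\lambda)=H\ot_{\CC\Pi}\CC_\chi$, with
$\delta(h\ot1)=h_1gS(h_3)\ot h_2\ot1$. Up to any given degree, every module has a
finite filtration by quotients of shifted Verma modules. If $b(\lambda,\mu)=1$ for
all weights $\mu$ of $H$, the Yetter--Drinfeld condition holds for the
one--dimensional space of weight $\lambda$, which is then a quotient of
$M(\lambda)$.

To locate the eigenvalues of the monodromy we use Drinfeld's operator
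$\mathbf u(x)=S(x_{-1})x_0$. It is natural and satisfies
\[
\mathbf u(hx)=S^2(h)\mathbf u(x),\qquad
m_{X,Y}\,\mathbf u_{X\ot Y}=\mathbf u_X\ot\mathbf u_Y .
\]
On an element of $H(1)$ of weight $\alpha$, the map $S^2$ is multiplication by
$q(\alpha)^{-1}$. Also, the coproduct embeds $H(n)$ into $H(1)^{\ot n}$. So the
eigenvalues of $\mathbf u$ on vectors of weight $\mu$ have the form
$q(\lambda)^{-1}\prod_iq(\alpha_i)^{-1}$, where $\mu=\lambda+\sum_i\alpha_i$. Such
a number is $q(\mu)^{-1}$ times a product of values of $b$. We conclude:
\begin{equation}\label{eig}
\text{the eigenvalues of $m_{X,Y}$ are products of values of $b^{\pm1}$.}
\end{equation}
In a given degree only finitely many such products occur, and their list depends
only on the weights.

\begin{theorem}\label{four}
Let $W$ be as in \eqref{tri}. The eigenvalues of its cabled monodromies lie in the
group generated by the $q_{ij}q_{ji}$. If this group is contained in
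$e^{2\pi i\Lambda}$, then the representation of $P_3$ on any three tensor powers of
$W$ is of KZ type.
\end{theorem}
\begin{proof}
The first assertion is \eqref{eig}. For the second we may assume that $\Lambda$ is
countable. We show by induction on $n$ that the degree $n$ part of $X\ot Y\ot Z$ is
of KZ type. The induction runs over all modules, and over all pairs $(H,\Xi)$ of
the above kind with $b(\Xi,\Xi)\subset e^{2\pi i\Lambda}$.

If $X(0)=0$, the induction hypothesis applies after a shift. By Lemma~\ref{kz}(a),
we may thus assume that $X(0)$ is one--dimensional, of weight $\lambda$. Suppose
first that $b(\lambda,\mu)=1$ for all weights $\mu$ of $H$, $Y$ and $Z$. Up to
modules that vanish in degree zero, we may replace $X$ by $M(\lambda)$, and then by
its one--dimensional quotient. Now $P_3$ acts through $m_{Y,Z}$ alone, and the claim
is clear. We call this the neutral case.

In general, let $\zeta\in\CC$. Multiplication by
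$\exp(2\pi i\zeta\,\ell(b(\lambda,\mu)))$ on vectors of weight $\mu$ is a Hopf
automorphism of $H$, and it acts compatibly on all modules. Adjoin to $H$ a
group--like element $g_\zeta$ that implements it. Let $M_\zeta$ be the Verma module
of weight $(g_\zeta,1)$ over the enlarged algebra. The degree $n$ part of
\[
M_\zeta\ot X\ot Y\ot Z
\]
is a representation of $P_4$ that depends holomorphically on $\zeta$. By
\eqref{eig}, the eigenvalues of its Dehn twists are among the numbers
$e^{2\pi i(a+\zeta a')}$, with $(a,a')$ in a fixed finite subset of $\Lambda^2$.

Exclude the closed discrete set of $\zeta$ for which two exponents $a+\zeta a'$
differ by a non--zero integer. On the complement, which is connected, these
exponents define holomorphic families of bundles on $D_{12}$ and on $D_{123}$. The
points $0$ and $-1$ lie in the complement, and the induction hypothesis is
available at both of them.

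At $\zeta=0$, the triple $(M_\zeta,X,Y)$ is neutral, so the bundle on $D_{123}$ is
trivial. At $\zeta=-1$, the triple $(M_\zeta\ot X,Y,Z)$ is neutral, so the bundle
on $D_{12}$ is trivial. Non--triviality is an analytic condition. Hence both bundles
are trivial for all but countably many $\zeta$.

Choose such a $\zeta$ for which $\Lambda+\zeta\Lambda$ is non--resonant, and apply
Lemma~\ref{kz}(b) to this group. The bundle on $D_{234}$ is trivial. Its
representation has the degree $n$ part of $M_\zeta(0)\ot X\ot Y\ot Z$ as a direct
summand. The exponents of this summand lie in $\Lambda$, so it is of KZ type.
\end{proof}

\section{The supergroup of a generic braided category}
We return to $\cC$, with $\Gamma$ torsion--free. Every object of $\cC$ is a
subquotient of a sum of powers of $V$. By Theorems~\ref{three} and \ref{four}, all
monodromy eigenvalues of $\cC$ therefore lie in the group generated by the
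$q_{ij}q_{ji}$, and this group is $\Gamma$. So $\Gamma$ is free abelian of finite
rank. Choosing logarithms of a basis, we get a non--resonant $\Lambda$ with
$e^{2\pi i\Lambda}=\Gamma$.

Fix an exact faithful linear functor from $\cC$ to vector spaces. By the same
theorems and Lemma~\ref{kz}(a), the representation of $P_3$ on any three objects is
of KZ type. By Lemma~\ref{kz}(b), so is the representation of $P_4$ on any four
objects.

Let $\mathrm{PaB}_n$ be the groupoid of parenthesized braids \cite{Bar}. Objects
$X_1,\dots,X_n$ give a representation $p\mapsto X_p$ of it, where $p$ is a bracketed
ordering. A KZ system on a space $E$ also gives one \cite{Dri}. It assigns $E$ to
every $p$, the operator $\Phi_{\rm KZ}(t_{I,J},t_{J,K})$ to the rebracketing of three
blocks $I,J,K$, and $e^{\pi it_{I,J}}$ to the crossing of two blocks. Here
$t_{I,J}=t_{I\cup J}-t_I-t_J$, and the associators exist by non--resonance.

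For $n\le4$ we thus have isomorphisms $\phi_p:E\to X_p$ from the representation of a
KZ system. Consider the operators
\[
a_{p',p}=\phi_{p'}\phi_p^{-1},\qquad \phi_p\,t_{ij}\,\phi_p^{-1}.
\]
By full faithfulness, they do not depend on the choices made, and they commute with
all morphisms between representations of KZ type. In particular, they preserve all
subrepresentations of finite direct sums. By the density theorem, they are given by
linear combinations of parenthesized braids, and the same combination can be used for
any finite number of representations. They are therefore natural morphisms in $\cC$,
compatible with tensoring by a further object. They are also compatible with
replacing $X_i$ by a tensor product, because cabling a KZ system adds the
corresponding $t_{ij}$.

Since $a_{p'',p'}a_{p',p}=a_{p'',p}$, the operators for $n=3$ and $n=2$ satisfy the
pentagon and hexagon identities, and the new braiding is an involution. The unit
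constraints are unchanged, since the $t_{ij}$ involving $\one$ vanish. We obtain a
symmetric monoidal structure on $(\cC,\ot)$, which is rigid by Lemma~\ref{change}. By
Deligne's theorem it is $\Rep(G,z)$, and $G$ is algebraic because $\cC$ is finitely
generated.

The natural endomorphism $t=\ell(m)$ is symmetric and additive in each argument. It
is therefore an even supersymmetric invariant element of $\g\ot\g$. By construction,
the original associator and braiding are those of $\KZ(G,z,t)$. The construction
commutes with braided equivalences, and it recovers $\Rep(G,z)$ and $t$ from
$\KZ(G,z,t)$.

Conversely, a Drinfeld category with non--resonant $t$ is rigid by
Lemma~\ref{change}. It has moderate growth, and its monodromy eigenvalues lie in a
group $e^{2\pi i\Lambda}\cong\Lambda$. This completes the proof of the main theorem.

\begin{theorem}\label{five}
Let $\cC=\la V_0\ra$ be a complex braided tensor category of moderate growth. Suppose
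that the eigenvalues of the monodromies $m_{V_0^a,V_0^b}$ generate a torsion--free
group $\Gamma$. Then $\Gamma$ is finitely generated. For each non--resonant $\Lambda$
with $e^{2\pi i\Lambda}=\Gamma$, there is a braided equivalence
\[
\cC\simeq\KZ(G,z,t),
\]
where $G$ is an algebraic supergroup and $t$ has its eigenvalues in $\Lambda$. Given
$\Lambda$, the triple $(G,z,t)$ is unique up to isomorphism. Conversely, every
Drinfeld category with non--resonant $t$ satisfies the hypotheses.
\end{theorem}

Finally, let $R$ be an invertible and skew--invertible solution of the Yang--Baxter
equation on a finite--dimensional complex (super)space $V_0$. The Hopf envelope of its
RTT bialgebra is coquasitriangular \cite{Hay}. Its finite--dimensional comodules form
a braided tensor category generated by $V_0$, which has moderate growth because length
is bounded by dimension. Call $R$ \emph{generic} if the corresponding group $\Gamma$ is
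torsion--free. Theorem~\ref{five} then specializes as follows.

\begin{theorem}\label{six}
Let $R$ be generic. The comodule category of its RTT Hopf (super)algebra, and of every
coquasitriangular Hopf quotient of it, is the Drinfeld category of an algebraic
supergroup $G$. In particular, there is a $G$--module $E$ such that, for all $n$, the
action of $\CC B_n$ on $V_0^n$ defined by $R$ has the same kernel as the monodromy
action of the KZ equations on $E^n$.
\end{theorem}

\section{Discussion}
Theorem~\ref{six} applies to $\mathrm{SPO}_q(2n|2m)$ for every $q\in\CC^\times$ that is
not a root of unity. This Hopf superalgebra is coquasitriangular by Theorem~2 of
Ref.~\cite{Sch}. Its braid representations factor through Birman--Wenzl--Murakami
algebras in which the eigenvalues of the full twists are powers of $q$. The proof
above uses nothing else about the $R$--matrix.

The equivalence of Theorem~\ref{five} leaves the abelian category and the tensor
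product bifunctor unchanged. So the simple objects, extension groups, fusion rules and
invertible objects of a generic quantum supergroup are those of a classical
supergroup. Moreover, $\zeta t$ is non--resonant for all but countably many
$\zeta\in\CC$. Every generic braided category of moderate growth with a generator thus
belongs to a one--parameter family through a symmetric category. The existence of a
classical limit is a conclusion of the theorem.

Neither hypothesis can be omitted. Deligne's interpolation categories are symmetric,
but they do not have moderate growth. The Fibonacci category has moderate growth, but
its fusion rules are not those of a supergroup. Theorem~\ref{two} holds without any
assumption on $\Gamma$, and may be useful at roots of unity as well.

Our results concern comodule categories, and we have not classified their fiber
functors. In particular, $E$ may have smaller dimension than $V_0$. This happens for
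Temperley--Lieb $R$--matrices of large size, for which $E$ is two--dimensional. Nor do
we compare $\KZ(G,z,t)$ with a particular Drinfeld--Jimbo presentation.

\end{document}
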